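\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Lag}{\mathcal L}
\newcommand{\Var}{\mathcal V}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em,itemsep=3pt}

\title[Sharp divergence of interpolation]{Degree margins and sharp almost everywhere\\ divergence of polynomial interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how fast polynomial interpolation must diverge almost everywhere. For each $n$, let $n$ nodes in $[-1,1]$ be given, and allow the interpolant any degree below $n+r_n$, where the margin $r_n=o(n)$ is prescribed. Put $\ell_n=\min\{\log\log n,\log(n/(r_n+1))\}$. Whenever $b_n=o(\ell_n)$, there is a continuous function for which every sequence of interpolants satisfies $\limsup_n|p_n(x)|/b_n=\infty$ almost everywhere. This answers a question of Erd\H os. The scale is exact: for suitable nodes, every continuous function has interpolants that are $o(\ell_n)$ almost everywhere. In particular, the optimal rate in the Erd\H os--V\'ertesi divergence theorem for Lagrange interpolation is $\log\log n$.
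\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

The theorem of Erd\H os and V\'ertesi \cite{EV1980} states that, however the nodes are chosen, the Lagrange interpolants of some continuous function are unbounded almost everywhere. At suitable nodes, uniform convergence is restored by letting the degree exceed the number of nodes by a fixed fraction \cite{Bernstein1932,EKS1989}. We study the range between these two results. There are two questions: whether a margin of $o(n)$ extra degrees can prevent divergence, and how slow the divergence can be made.

Let $I=[-1,1]$, and let $C(I)$ be the space of real continuous functions with the uniform norm $\|\cdot\|$. Polynomials are real, and $|E|$ is the Lebesgue measure of $E$. An \emph{array} is a sequence of sets $X_n\subset I$ with $\#X_n=n$. A \emph{margin} is a sequence of integers $r_n\ge0$. Given both, we call a sequence of polynomials $(p_n)$ \emph{admissible} for $f\in C(I)$ if
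\begin{equation}\label{eq:admissible}
 \deg p_n<n+r_n,\qquad p_n=f\ \text{ on }X_n\qquad(n\ge1).
\end{equation}
The $p_n$ need not depend linearly on $f$. When $r_n=0$, the only choice is the Lagrange interpolant $\Lag_nf$.

Erd\H os asked whether, for every array and every margin $r_n=o(n)$, there is an $f\in C(I)$ such that every admissible sequence fails to converge to $f$ almost everywhere. The question appears in the collection \cite{Booklet1999} and is Problem~1152 in \cite{Bloom}, where the degree bound is written as $(1+\varepsilon_n)n$ with $\varepsilon_n\to0$. We show that the answer is yes, and that the exact scale of divergence is
\begin{equation}\label{eq:ell}
 \ell_n=\min\Bigl\{\log\log n,\ \log\frac{n}{r_n+1}\Bigr\}.
\end{equation}
Note that $\ell_n\to\infty$ when $r_n=o(n)$.

\begin{theorem}[Sharp universal divergence]\label{thm:main}
Let $r_n=o(n)$.
\begin{enumerate}
\item For every array and every positive sequence $b_n=o(\ell_n)$, there is a dense $G_\delta$ set of functions $f\in C(I)$ for which every admissible sequence satisfies
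\begin{equation}\label{eq:divergence}
 \limsup_{n\to\infty}\frac{|p_n(x)|}{b_n}=\infty
 \qquad\text{for almost every }x\in I.
\end{equation}
\item There is an array for which every $f\in C(I)$ has an admissible sequence with $p_n(x)=o(\ell_n)$ for almost every $x\in I$.
\end{enumerate}
\end{theorem}

The case $b_n=1$ answers Erd\H os's question. The null set in \eqref{eq:divergence} must be allowed to depend on $(p_n)$, since one extra degree suffices to interpolate at any given point. No regularity is assumed of $(r_n)$ or $(b_n)$.

For Lagrange interpolation, the Lebesgue constants of every array are at least of order $\log n$ \cite{Faber1914}. The growth that one function can always be made to attain almost everywhere is much smaller.

\begin{theorem}[The rate for Lagrange interpolation]\label{thm:lagrange}
For a positive nondecreasing sequence $(b_n)$, the following are equivalent.
\begin{enumerate}
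\item $\liminf_n b_n/\log\log n=0$.
\item For every array, some $f\in C(I)$ satisfies $\limsup_n|\Lag_nf(x)|/b_n=\infty$ almost everywhere.
\item For every array, some $f\in C(I)$ satisfies $\limsup_n|\Lag_nf(x)|/b_n>0$ on a set of positive measure.
\end{enumerate}
Moreover, there is one explicit array such that every $f\in C(I)$ satisfies
\begin{equation}\label{eq:slow}
 \Lag_nf(x)=o(\log\log n)\qquad\text{for almost every }x\in I.
\end{equation}
\end{theorem}

Without a rate, the margins that force divergence for all arrays can be described completely.

\begin{theorem}[Margin dichotomy]\label{thm:dichotomy}
\leavevmode
\begin{enumerate}
\item If $\liminf_n r_n/n=0$, then for every array there is a dense $G_\delta$ set of $f\in C(I)$ all of whose admissible sequences are unbounded almost everywhere.
\item Let $X_n$ be the zero set of the $n$th Chebyshev polynomial. If $\liminf_n r_n/n>0$, every $f\in C(I)$ is the uniform limit of an admissible sequence. Each $f\in C(I)$ also has this property for some margin $r_n=o(n)$ that depends on $f$.
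\end{enumerate}
\end{theorem}

Part (ii) is classical in substance. We include it to show that the hypothesis and the order of quantifiers in (i) cannot be changed.

\subsection{Earlier work and organization}
Gr\"unwald \cite{Grunwald1936} and Marcinkiewicz \cite{Marcinkiewicz1937} proved everywhere divergence at the Chebyshev nodes. The Erd\H os--V\'ertesi theorem is the case $r_n=0$, $b_n=1$ of Theorem~\ref{thm:main}(i), and we do not use it. The scale $\log\log n$ appears in a lower bound of Erd\H os and Hal\'asz \cite{EH1991} for arithmetic means of Chebyshev interpolants. Erd\H os, Kro\'o and Szabados \cite{EKS1989} characterized the arrays for which every fixed-fraction margin gives near-best uniform approximation.

For small margins, the earlier lower bounds known to us concern the uniform norm. Shekhtman \cite{Shekhtman1988} studied linear interpolating operators. Yang \cite{Yang2026} recently obtained the optimal logarithmic order for arbitrary nodes, using an estimate of Olevskii and Ulanovskii \cite{OU2018}, and also treated random sign data. For $r_n=0$, Tao \cite{Tao2026} proved sharp lower bounds for the Lebesgue function on subintervals. These results do not say on how large a set the interpolants of one function must be large.

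Theorem~\ref{thm:dichotomy} is modelled on the dichotomy of Colbrook and Drysdale \cite[Theorem~1.4]{CD2026} for convex approximation on expanding intervals. There too, each target has its own margin $o(n)$, while no prescribed margin serves all targets. They use a functional that annihilates polynomials to obtain a lower bound that survives the margin, and then Baire's theorem to produce a single target. We use Baire's theorem in the same way, and our divided differences resemble their functional. Such a functional only shows that an interpolant is large somewhere. The additional step is a counting argument over sign patterns, which makes every interpolant large inside almost every cell of a fine partition. The local estimate in Lemma~\ref{lem:local} adapts the Erd\H os--Tur\'an inequality for adjacent fundamental polynomials \cite{ET1940} and its use in \cite{ES1978}.

The upper bound \eqref{eq:slow} relies on the variational Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW2012}, in the sparse form due to Di Plinio, Do and Uraltsev \cite{DDU2018}. This is the only deep result that we quote.

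Section~\ref{sec:tools} contains three elementary estimates. Section~\ref{sec:lower} proves the divergence assertions and Theorem~\ref{thm:dichotomy}. Section~\ref{sec:upper} constructs the array in \eqref{eq:slow} and completes the proofs of Theorems~\ref{thm:main} and \ref{thm:lagrange}.

\section{Local estimates and common interpolation tools}\label{sec:tools}

We need one lower bound for regions where the nodes are dense, one for regions where they leave gaps, and an upper bound at the Chebyshev nodes. For a finite set $V\subset\R$, write $\omega_V(x)=\prod_{v\in V}(x-v)$. The letters $c,C$ and the symbols $O$, $\asymp$ refer to positive absolute constants. The integer parameter $L$ is always assumed to exceed a sufficiently large absolute constant.

\subsection{A local Lebesgue sum}
The first estimate holds however the nodes outside a given interval are placed.

\begin{lemma}[Local lower bound]\label{lem:local}
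There is an absolute constant $0<c_1\le1$ with the following property. Let $B$ be a bounded open interval, divided into $L^5$ equal open subintervals. Suppose that $Z\subset B$ meets each of them and $\#Z\le L^8$. Then there is an interval $U\subset B\setminus Z$ with $|U|=L^{-17}|B|$ such that
\begin{equation}\label{eq:local}
 \sum_{z\in Z}\frac1{|\omega_V'(z)|}\ge\frac{c_1\log L}{|\omega_V'(\xi)|}
\end{equation}
for every $\xi\in U$ and every finite $V\subset\R$ with $V\cap B=Z\cup\{\xi\}$.
\end{lemma}
\begin{proof}
By affine invariance, take $B=(-1,1)$. Put $D=L^8$, and let $\xi_0$ maximize $|\omega_Z(x)|e^{-12Dx^2}$ on $[-1,1]$. Chebyshev's growth inequality gives
\[
 \max_{|x|\le1}|\omega_Z(x)|\le8^D\max_{|x|\le1/4}|\omega_Z(x)|.
\]
Since $8e^{-3}<e^{-3/4}$, it follows that $|\xi_0|<1/2$. Define
\[
 g(x)=\frac{\omega_Z(x)}{\omega_Z(\xi_0)}\,e^{-24D\xi_0(x-\xi_0)}.
\]
Then $g(\xi_0)=1$, and maximality gives
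\begin{equation}\label{eq:g-bound}
 |g(x)|\le e^{12D(x-\xi_0)^2}\le e^{12}\qquad(|x-\xi_0|\le L^{-4}).
\end{equation}
In particular, $|\omega_Z(x)|\le e^{24}|\omega_Z(\xi_0)|$ for $|x-\xi_0|\le1/D$. Bernstein's inequality yields $|g'|\le CD^2=CL^{16}$ on the middle half of that interval. Hence $g\ge1/2$ on $U=[\xi_0-L^{-17},\xi_0+L^{-17}]$.

Let $z<z'$ be consecutive points of $Z$ within distance $L^{-4}$ of $\xi_0$. The logarithm of $|g(x)|/((x-z)(z'-x))$ is concave on $[z,z']$. Comparing its value at the midpoint with its values at the endpoints gives $|g'(z)g'(z')|^{1/2}\le4e^{12}/(z'-z)$, by \eqref{eq:g-bound}. Therefore
\begin{equation}\label{eq:pair}
 \frac1{|g'(z)|}+\frac1{|g'(z')|}\ge c(z'-z).
\end{equation}

Now fix $\xi$ and $V$. On $B$ we have $|\omega_V(x)|=|x-\xi|\,|g(x)|\,e^{\kappa(x)}$ with $\kappa$ concave, because the remaining zeros are real and lie outside $B$. Thus $\kappa\le\kappa(\xi)$ on at least one side of $\xi$. By symmetry, suppose this is the right side. Let $z_1<\dots<z_k$ be the points of $Z$ in $(\xi,\xi_0+L^{-4}]$. Every subinterval of $B$ of length $4L^{-5}$ meets $Z$, so \eqref{eq:pair} gives
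\[
 \sum_{i=1}^k\frac{|\omega_V'(\xi)|}{|\omega_V'(z_i)|}
 \ge\frac12\sum_{i=1}^k\frac1{(z_i-\xi)|g'(z_i)|}
 \ge c\sum_{i=1}^{k-1}\frac{z_{i+1}-z_i}{z_{i+1}-\xi}
 \ge c\int_{4L^{-5}}^{L^{-4}/2}\frac{\dd u}{u+4L^{-5}}.
\]
The integral is at least $\log(L/16)$, which proves \eqref{eq:local}.
\end{proof}

\subsection{Intervals without nodes}
A polynomial that alternates in sign at the nodes has few zeros to spare. This forces it to be large in most long gaps.

\begin{lemma}[Gap estimate]\label{lem:gaps}
Let $Y\subset I$ have $\nu\ge L$ points, let $1\le M\le L$, and let $r\ge0$ be an integer. Suppose that $\deg p<\nu+r$, and that the values of $p$ at successive points of $Y$ alternate in sign and have modulus at least $1/3$. Let $P_1,\dots,P_{r+1}\subset I\setminus Y$ be disjoint open intervals of length at least $h=L/(3\nu)$. Then some $P_i$ contains an interval of length $1/\nu$ on which $|p|>M$.
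\end{lemma}
\begin{proof}
Put $\mu=\lfloor\nu/6\rfloor$. The formula
\[
 \tau(2\sin\varphi)=10M\cos(4\mu\varphi)\,\frac{\sin^2\mu\varphi}{\mu^2\sin^2\varphi}
\]
defines a polynomial of degree less than $\nu$, with $|\tau(u)|\le40M/(\mu u)^2$ for $|u|\le2$. For $j=-1,0,1$, we have $(-1)^j\tau(2\sin\varphi)>2M$ when $|4\mu\varphi-j\pi|\le\pi/3$. In the variable $u=2\sin\varphi$, these three intervals have length at least $1/\nu$ and lie in $|u|\le C/\nu<h/2$.

Let $a_i$ be the midpoint of $P_i$, and put $T(x)=\sum_i\tau(x-a_i)$. The $a_i$ are $h$-separated. At any $x\in I$, the terms with $|x-a_i|\ge h/2$ therefore have total modulus at most $CM/(\mu h)^2\le C/L<1/3$. Hence $|T|<1/3$ on $Y$. Also, each $P_i$ contains three successive intervals of length $1/\nu$ on which $T<-M$, $T>M$ and $T<-M$, respectively.

Suppose that each of these intervals contains a point where $|p|\le M$. Then $p-T$ has two zeros in each $P_i$. It alternates in sign on $Y$, so it also has a zero in each of the $\nu-1$ gaps of $Y$, and at most $r+1$ of these gaps contain some $P_i$. The nonzero polynomial $p-T$ thus has at least $(\nu-1)-(r+1)+2(r+1)=\nu+r$ zeros, which exceeds its degree.
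\end{proof}

\subsection{Chebyshev nodes}
The following is the standard estimate for de la Vall\'ee Poussin interpolation; see \cite[Sect.~5]{Yang2026} for a version with the sharp constant. We write $E_{n-1}(f)$ for the distance in $C(I)$ from $f$ to the polynomials of degree less than $n$.

\begin{lemma}[Interpolation with a margin]\label{lem:chebyshev}
For $1\le r\le n$ and $f\in C(I)$, there is a polynomial $p$ of degree less than $n+r$ that agrees with $f$ at the zeros of the $n$th Chebyshev polynomial and satisfies
\[
 \|f-p\|\le C\bigl(1+\log(n/r)\bigr)E_{n-1}(f).
\]
\end{lemma}
\begin{proof}
After subtracting a best approximant, we may assume $\|f\|=E_{n-1}(f)$. The function
\[
 K(v)=\frac{\sin nv\,\sin rv}{4nr\sin^2(v/2)}
\]
is an even trigonometric polynomial of degree $n+r-1$. It equals one at $0$ and vanishes at the other multiples of $\pi/n$ modulo $2\pi$. Set $p(\cos\theta)=\sum_tf(\cos t)K(\theta-t)$, where $t$ runs over the zeros of $\cos nt$ in $(-\pi,\pi)$. Then $p$ interpolates $f$. The estimate follows by summing the bound $|K(v)|\le C\min\{1,(n|v|)^{-1},(nrv^2)^{-1}\}$, valid for $|v|\le\pi$.
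\end{proof}

\section{Divergence for a prescribed margin}\label{sec:lower}

The main step concerns a single set of nodes. Put $c_0=c_1/4$.

\begin{proposition}[An obstruction spread over the interval]\label{prop:one-row}
Let $r\ge1$ be an integer, and let $Y\subset I$ have $\nu\ge L^8r$ points. There is $y:Y\to[-1,1]$ with the following property. If $\deg p<\nu+r$ and $p=y$ on $Y$, then
\begin{equation}\label{eq:one-row}
 \bigl|\{x\in E:|p(x)|>c_0\log L\}\bigr|\ge L^{-19}\bigl(|E|-22/L\bigr)
\end{equation}
for every closed set $E\subset I$ with at most $r$ boundary points.
\end{proposition}

For the proof, put $M=c_0\log L$ and $m=\lceil\nu/L^7\rceil$. Then $r\le m/L$ and $m\le2\nu/L^7$. Divide $I$ into $m$ equal open \emph{cells}, each cell into $3L$ equal open \emph{blocks}, and each block into $L^5$ equal open \emph{pieces}. A piece has length $2/(3mL^6)\ge L/(3\nu)$.

A cell is \emph{crowded} if it contains more than $L^8$ points of $Y$. It is \emph{sparse} if one of its pieces misses $Y$, and \emph{regular} if it is neither crowded nor sparse. At most $m/L$ cells are crowded.

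\subsection{An annihilating functional}
Split the blocks of each regular cell into $L$ \emph{groups} of three consecutive blocks. Let $G$ be a group, with blocks $B_0,B_1,B_2$ from left to right. Choose a spare node $z_G\in Y\cap B_0$. For $i=1,2$, let $U_{G,i}\subset B_i$ be the interval that Lemma~\ref{lem:local} assigns to $Y\cap B_i$; we call it a \emph{test interval}. Put $Z_G=Y\cap(B_1\cup B_2)$, and define $v_G:Y\to\{-1,0,1\}$ by
\[
 v_G(z)=\sgn\bigl(\omega_Y'(z)(z-\xi_1)(z-\xi_2)\bigr)\quad(z\in Z_G),
 \qquad v_G=0\ \text{ on }Y\setminus Z_G,
\]
where $\xi_i\in U_{G,i}$. Test intervals contain no nodes, so $v_G$ does not depend on the choice of $\xi_1,\xi_2$.

\begin{lemma}\label{lem:functional}
Let $\mathcal G$ be a set of at least $r$ groups. Suppose that $\deg q<\nu+r$ and $q=\sum_{G\in\mathcal G}\pm v_G$ on $Y$, with any choice of signs. Then $|q|\ge c_1\log L$ throughout some test interval of some $G\in\mathcal G$.
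\end{lemma}
\begin{proof}
Otherwise, choose in each of these test intervals a point where $|q|<c_1\log L$, and let $\Xi$ be the set of the $2\#\mathcal G$ chosen points. For $S\subset\{z_G:G\in\mathcal G\}$, put $V=(Y\setminus S)\cup\Xi$. For $G\in\mathcal G$ and $z\in Z_G$,
\[
 \omega_V'(z)=\omega_Y'(z)\,\omega_\Xi(z)/\omega_S(z).
\]
The only points of $\Xi\cup S$ in the convex hull of $B_1\cup B_2$ are the two chosen for $G$. Hence $q\,\omega_V'$ has a constant sign on $Z_G$. Adding $z_G$ to $S$ reverses this sign exactly for the groups to the left of $G$. We can therefore choose $S$, without using the leftmost group, so that the sign is the same for all $G\in\mathcal G$.

With this choice, $\#V\ge\nu+\#\mathcal G+1\ge\deg q+2$. The divided difference $\sum_{z\in V}q(z)/\omega_V'(z)$ consequently vanishes. Its nonzero terms at points of $Y$ all have the same sign, so
\[
 \sum_{G\in\mathcal G}\sum_{z\in Z_G}\frac1{|\omega_V'(z)|}
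 \le\sum_{\xi\in\Xi}\frac{|q(\xi)|}{|\omega_V'(\xi)|}
 <c_1\log L\sum_{\xi\in\Xi}\frac1{|\omega_V'(\xi)|}.
\]
Summing \eqref{eq:local} over the blocks that meet $\Xi$ gives the opposite inequality.
\end{proof}

\subsection{Choice of the signs}
Lemma~\ref{lem:functional} does not say where the polynomial is large. To localize, we apply it to differences of interpolants whose data agree outside a prescribed family of cells.

\begin{proof}[Proof of Proposition~\ref{prop:one-row}]
For a vector $\varepsilon=(\varepsilon_G)$ of signs indexed by all the groups, define
\[
 y_\varepsilon=\tfrac23\sgn\omega_Y'+\tfrac13\sum_G\varepsilon_Gv_G\qquad\text{on }Y.
\]
These values alternate in sign, and $1/3\le|y_\varepsilon|\le1$. In this proof, an interpolant always has degree less than $\nu+r$. Call a polynomial $p$ \emph{small} on a regular cell if $|\{x\in U:|p(x)|>M\}|<|U|/2$ for every test interval $U$ in that cell.

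Put $a=\lceil8m/L\rceil$. For a family $\mathcal A$ of $a$ regular cells, let $\Sigma_{\mathcal A}$ be the set of $\varepsilon$ for which some interpolant of $y_\varepsilon$ is small on every cell of $\mathcal A$. Suppose that $\varepsilon,\tilde\varepsilon\in\Sigma_{\mathcal A}$ agree on all groups outside these cells, and let $p,\tilde p$ be corresponding interpolants. The polynomial $q=\frac32(p-\tilde p)$ satisfies
\[
 q=\sum_{G:\ \varepsilon_G\ne\tilde\varepsilon_G}\varepsilon_Gv_G\qquad\text{on }Y.
\]
Each test interval in a cell of $\mathcal A$ contains a point where both $|p|$ and $|\tilde p|$ are at most $M$. At that point, $|q|\le3M<c_1\log L$. By Lemma~\ref{lem:functional}, the vectors $\varepsilon$ and $\tilde\varepsilon$ differ in fewer than $r$ coordinates.

Thus, once the signs outside $\mathcal A$ are fixed, the remaining $aL$ signs of the members of $\Sigma_{\mathcal A}$ lie in one Hamming ball of radius $r\le aL/4$. By Hoeffding's inequality, a uniformly random $\varepsilon$ belongs to $\Sigma_{\mathcal A}$ with probability at most $e^{-aL/8}\le e^{-m}$. There are at most $2^m$ families $\mathcal A$. Some $\varepsilon$ therefore belongs to no $\Sigma_{\mathcal A}$, and we take $y=y_\varepsilon$.

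Let $p$ be any interpolant of $y$. We count the cells $J$ that violate
\begin{equation}\label{eq:cell}
 \bigl|\{x\in J:|p(x)|>M\}\bigr|\ge L^{-19}|J|.
\end{equation}
Half of a test interval has length $L^{-18}|J|/6$, so \eqref{eq:cell} holds on every regular cell on which $p$ is not small. At most $a-1\le8m/L$ regular cells remain. Since $1/\nu\ge L^{-7}|J|/2$, Lemma~\ref{lem:gaps} shows that at most $r\le m/L$ sparse cells violate \eqref{eq:cell}.

Discard these cells, the crowded cells, and the cells that contain a boundary point of $E$. This removes at most $11m/L$ cells, of total length at most $22/L$. Each remaining cell satisfies \eqref{eq:cell} and is either contained in $E$ or disjoint from it. This proves \eqref{eq:one-row}.
\end{proof}

\subsection{Combining several sets of nodes}
Fix an array and a margin. An \emph{$L$-chain} is a list of integers $n_1,\dots,n_K$, with $K=L^{20}$, such that
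\begin{equation}\label{eq:chain}
 n_j\ge L^9n_{j-1},\qquad r_{n_j}\le n_j/L^9\qquad(1\le j\le K),
\end{equation}
where $n_0=1$. The sets $X_{n_j}$ may overlap. We deal with this by treating previously used nodes as part of the margin.

\begin{lemma}\label{lem:chain}
For every $L$-chain there is $g\in C(I)$ with $\|g\|\le1$ such that, whenever $\deg q_j<n_j+r_{n_j}$ and $q_j=g$ on $X_{n_j}$ for $1\le j\le K$,
\[
 \Bigl|\Bigl\{x\in I:\max_{j}|q_j(x)|\le c_0\log L\Bigr\}\Bigr|\le\frac{24}L.
\]
\end{lemma}
\begin{proof}
Put $Y_j=X_{n_j}\setminus\bigcup_{1\le i<j}X_{n_i}$, $\nu_j=\#Y_j$ and $R_j=\lfloor10n_j/L^9\rfloor$. Since $\sum_{1\le i<j}n_i\le2n_j/L^9$, we have
\[
 \nu_j\ge n_j/2\ge L^8R_j,\qquad n_j+r_{n_j}\le\nu_j+R_j.
\]
Let $y_j$ be given by Proposition~\ref{prop:one-row} for $Y_j$ and $R_j$. The $Y_j$ are finite and disjoint, so some piecewise linear $g$ with $\|g\|\le1$ equals $y_j$ on each $Y_j$.

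Let $E_0=I$ and $E_j=\{x\in E_{j-1}:|q_j(x)|\le c_0\log L\}$. As $\deg q_i<2n_i$, the set $E_{j-1}$ has at most $2+4\sum_{1\le i<j}n_i\le R_j$ boundary points. By \eqref{eq:one-row},
\[
 |E_j|-22/L\le(1-L^{-19})\bigl(|E_{j-1}|-22/L\bigr).
\]
Hence $|E_K|\le22/L+2e^{-L}\le24/L$.
\end{proof}

\subsection{A single function by Baire's theorem}

\begin{proposition}[A criterion for divergence]\label{prop:baire}
Let $b_n>0$. Suppose that, for every $\eta>0$, there are arbitrarily large $L$ admitting an $L$-chain with $\max_jb_{n_j}\le\eta\log L$. Then, for all $f$ in a dense $G_\delta$ subset of $C(I)$, every admissible sequence satisfies \eqref{eq:divergence}.
\end{proposition}
\begin{proof}
For $k\ge1$, let $\mathcal F_k$ consist of those $f$ that have an admissible sequence for which the set
\begin{equation}\label{eq:bounded-set}
 \{x\in I:|p_n(x)|\le kb_n\text{ for all }n\}
\end{equation}
has measure at least $1/k$. Every $f$ outside $\bigcup_k\mathcal F_k$ has the required property. It suffices to show that each $\mathcal F_k$ is closed and has empty interior.

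Let $f_i\in\mathcal F_k$ converge to $f$, with admissible sequences $(p_{n,i})_n$ and corresponding sets $A_i$ in \eqref{eq:bounded-set}. For fixed $n$, the Remez inequality bounds $\|p_{n,i}\|$ independently of $i$. After a diagonal extraction, $p_{n,i}\to p_n$ for every $n$, and $(p_n)$ is admissible for $f$. The points that belong to infinitely many of the remaining $A_i$ form a set of measure at least $1/k$, and this set is contained in \eqref{eq:bounded-set}. Thus $f\in\mathcal F_k$.

Suppose that $\mathcal F_k$ has an interior point. It then contains a closed ball of radius $\delta>0$ about some polynomial $P$. Choose $L>24k$ and an $L$-chain such that
\[
 n_1>\deg P,\qquad k\max_jb_{n_j}+\|P\|\le\delta c_0\log L.
\]
Let $g$ be given by Lemma~\ref{lem:chain}, and let $(p_n)$ witness $P+\delta g\in\mathcal F_k$. The polynomials $q_j=(p_{n_j}-P)/\delta$ satisfy the hypotheses of that lemma. They are all bounded by $c_0\log L$ on a set of measure at least $1/k>24/L$, a contradiction.
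\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For large $k$, put $m_k=2^{k^2}$ and $L_k=\lfloor\exp(\ell_{m_k}/50)\rfloor$. Then $L_k\to\infty$ and $L_k\le k^{1/25}$, so $\sum_kL_k^{-22}=\infty$. Each value of $L_k$ occurs finitely often, and $\sum_LL^{20}L^{-22}<\infty$. Hence there are arbitrarily large $L$ with $L_k=L$ for at least $L^{20}$ indices $k$.

For these indices, $k\ge L^{25}$ and
\[
 \frac{m_k}{m_{k-1}}=2^{2k-1}\ge L^9,\qquad
 \frac{m_k}{r_{m_k}+1}\ge L^{50},\qquad
 \ell_{m_k}<50\log(L+1).
\]
Any $L^{20}$ of the corresponding $m_k$ form an $L$-chain, on which $b_{m_k}=o(\log L)$ as $L\to\infty$. Proposition~\ref{prop:baire} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lagrange}: sufficiency]
Assume (i), and let $n\to\infty$ along a sequence on which $b_n=o(\log\log n)$. Put $L=\lfloor(\log n)^{1/21}\rfloor$ and $n_j=L^{9j}$ for $1\le j\le L^{20}$. This is an $L$-chain for the zero margin. Since $\log n_j\le9L^{20}\log L\le\log n$, we have $b_{n_j}\le b_n=o(\log L)$. Proposition~\ref{prop:baire} gives (ii), which implies (iii).
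\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
If $\liminf r_n/n=0$, there are $L$-chains for every $L$, and (i) is Proposition~\ref{prop:baire} with $b_n=1$. For the first assertion of (ii), apply Lemma~\ref{lem:chebyshev} with $r=\min\{r_n,n\}$ for large $n$. For the second, take $r_n=1+\lfloor nE_{n-1}(f)\rfloor$ and use $t\log(1/t)\to0$ as $t\downarrow0$.
\end{proof}

\section{Nodes with the slowest divergence}\label{sec:upper}

When the sets $X_n$ are nearly disjoint, a function can be adapted to each of them separately. To prevent this, we draw about $N/\log^2N$ consecutive sets almost entirely from four fixed grids. The corresponding interpolants are then controlled by one maximal operator of Carleson type.

Until the end of Section~\ref{sec:maximal}, $N$ is a large integer, $s$ is an integer, and
\begin{equation}\label{eq:range}
 1\le s\le N/\log^2N,\qquad n=N+s.
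\end{equation}

\subsection{The nodes and their polynomial}
Write $\langle u\rangle=\lfloor u+1/2\rfloor$, and define
\[
 \Phi(t)=Nt+\frac\pi4\Bigl\langle\frac{4st}\pi\Bigr\rangle,\qquad
 \mathcal N(t)=\Bigl\langle\frac{\Phi(t)}\pi\Bigr\rangle.
\]
The phase $\Phi$ has slope $N$ and jumps by $\pi/4$ on $\mathcal T=\{t:\cos4st=0\}$. The function $\mathcal N$ is nondecreasing and has unit jumps; let $\Lambda$ be its set of jump points. Away from $\Lambda$ it is odd, it vanishes near $0$, and $\mathcal N(t+\pi)=\mathcal N(t)+n$. Thus $\Lambda$ is symmetric and $\pi$-periodic, with exactly $n$ points in $(0,\pi)$. Consecutive points of $\Lambda$ are between $3\pi/(4N)$ and $\pi/N$ apart. Set
\begin{equation}\label{eq:nodes}
 X_{N,s}=\{\cos t:t\in\Lambda\},\qquad
 \Omega(\theta)=2^n\prod_{x\in X_{N,s}}(\cos\theta-x).
\end{equation}
The size of $\Omega$ is described by
\[
 w(u)=|2\cos4u|^{1/4},\qquad
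 d(t)=\frac1N+\dist(t,\mathcal T),\qquad
 \rho(t)=(s\,d(t))^{1/4}.
\]
We have $d\le1/s$ and $w(st)\asymp(s\dist(t,\mathcal T))^{1/4}\le\rho(t)\le1$. Call $t$ \emph{remote} if $\dist(t,\mathcal T)\ge2\pi/N$. At remote points, $w(st)\asymp\rho(t)$.

\begin{lemma}[The node polynomial]\label{lem:Omega}
For all real $\theta$ and all $t\in\Lambda$,
\begin{equation}\label{eq:Omega-size}
 |\Omega(\theta)|\asymp N\rho(\theta)\dist(\theta,\Lambda),\qquad
 |\Omega'(t)|\asymp N\rho(t).
\end{equation}
If $t\in\Lambda$ is remote, then $\sin\Phi(t)=\pm1$ and
\begin{equation}\label{eq:Omega-derivative}
 \frac1{\Omega'(t)}=-\frac{\sin\Phi(t)}{2Nw(st)}
 \Bigl(1+O\Bigl(\frac1{Nd(t)}+\frac1{\log N}\Bigr)\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi(u)=\langle u\rangle-u$, and for $2\pi$-periodic $h$ put
\[
 \mathcal H[h](\theta)=\mathrm{p.v.}\int_{-\pi}^{\pi}h(t)\,\tfrac12\cot\tfrac{\theta-t}2\dd t.
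\]
The expansion $\psi(u)=\sum_{k\ge1}(-1)^k\sin(2\pi ku)/(\pi k)$ gives
\begin{equation}\label{eq:sawtooth}
 \mathcal H\bigl[\psi((\mu t+\alpha)/\pi)\bigr](\theta)=\log|2\cos(\mu\theta+\alpha)|
\end{equation}
for positive integers $\mu$ and real $\alpha$. Next, $\log|\Omega(\theta)|=\int_{-\pi}^{\pi}\log|2\sin\frac{\theta-t}2|\dd\mathcal N(t)$, and this kernel has mean zero. Integration by parts yields
\[
 \log|\Omega|=\mathcal H[\mathcal N(t)-nt/\pi]
 =\mathcal H[\psi(\Phi(t)/\pi)]+\tfrac14\mathcal H[\psi(4st/\pi)]
\]
off $\Lambda\cup\mathcal T$. Both $\Omega$ and $\cos\Phi$ have sign $(-1)^{\mathcal N}$ there. By \eqref{eq:sawtooth},
\begin{equation}\label{eq:factorization}
 \Omega(\theta)=2\cos\Phi(\theta)\,w(s\theta)\,e^{R(\theta)},\qquad
 R(\theta)=\mathcal H\Bigl[\psi\Bigl(\frac{\Phi(t)}\pi\Bigr)
 -\psi\Bigl(\frac{\Phi(\theta)+N(t-\theta)}\pi\Bigr)\Bigr](\theta).
\end{equation}

The set $\mathcal T$ divides the circle into $8s$ equal arcs. The expression in square brackets vanishes on the arc containing $\theta$, and does not change as $\theta$ moves within that arc. So $R$ is continuous on each open arc, and \eqref{eq:factorization} holds for all $\theta\notin\mathcal T$. On each other arc, this expression has a primitive of size $O(1/N)$ and the cotangent is monotone. An arc at distance $\delta$ from $\theta$ therefore contributes $O(1/(N\delta))$. Summing over the arcs gives
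\[
 |R(\theta)|\le\frac C{N\dist(\theta,\mathcal T)}+\frac{Cs\log N}N.
\]
With \eqref{eq:range}, this proves \eqref{eq:Omega-derivative}. It also proves the first part of \eqref{eq:Omega-size} for remote $\theta$, where $|\cos\Phi(\theta)|\asymp N\dist(\theta,\Lambda)$.

It remains to consider $J=[\tau-3\pi/N,\tau+3\pi/N]$ with $\tau\in\mathcal T$. Let $\Lambda_\tau=\{t\in\Lambda:|t-\tau|<5\pi/N\}$, and put
\[
 u(\theta)=\log|\Omega(\theta)|-\sum_{t\in\Lambda_\tau}\log(N|\theta-t|)-\tfrac14\log(s/N).
\]
This function extends smoothly to $J$, with $u''(\theta)=-\sum_{t\in\Lambda\setminus\Lambda_\tau}(\theta-t)^{-2}=O(N^2)$. On $J$ we have $\rho\asymp(s/N)^{1/4}$, and the spacing of $\Lambda$ gives $\prod_{t\in\Lambda_\tau}N|\theta-t|\asymp N\dist(\theta,\Lambda)$. By the remote case, $u=O(1)$ at both endpoints of $J$. Hence $u=O(1)$ throughout $J$, which is the first part of \eqref{eq:Omega-size}. The second part follows by letting $\theta\to t$.
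\end{proof}

We record the integrals that will bound the error terms. For an interval $J$ with $|J|\le2/s$,
\begin{equation}\label{eq:w-integral}
 \int_J\frac{\dd u}{w(su)}\le Cs^{-1/4}|J|^{3/4}.
\end{equation}
Summing this over dyadic ranges of $|u-\theta|$ gives
\begin{equation}\label{eq:middle}
 \rho(\theta)\int_{d(\theta)/4\le|u-\theta|\le1/s}\frac{\dd u}{w(su)|\theta-u|}\le C.
\end{equation}

\begin{lemma}[Error integrals]\label{lem:errors}
Fix $\theta\in[0,\pi]$, and put
\[
 \Delta(t)=|\theta-t|+\frac1N,\qquad
 k(t)=\frac{\rho(\theta)}{\rho(t)\Delta(t)},\qquad
 \eta(t)=\frac1{\log N}+\Delta(t)+\frac1{N\Delta(t)}+\frac1{Nd(t)}.
\]
Then $\int_{-7}^7k(t)\eta(t)\dd t\le C$.
\end{lemma}
\begin{proof}
The sets $A_i=\{t:i/s\le|t-\theta|<(i+1)/s\}$, $0\le i\le11s$, cover $[-7,7]$. We treat the four terms of $\eta$ in order.

For $i\ge1$, \eqref{eq:w-integral} gives $\int_{A_i}k\le C/i$. On $A_0$, use $\rho(t)\asymp\rho(\theta)$ when $|t-\theta|\le d(\theta)/4$, and \eqref{eq:middle} otherwise. Thus $\int_{-7}^7k\le C\log N$. Next, $\int_{-7}^7k\Delta\le\int_{-7}^7\rho^{-1}\le C$ by \eqref{eq:w-integral}.

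Since $d(\theta)\le d(t)+|\theta-t|\le Nd(t)\Delta(t)$, we have $k\le N(N\Delta)^{-3/4}$. This gives $\int k/(N\Delta)\le C$. The set $A_0$ contains a bounded number of points of $\mathcal T$, so the same bound and the Cauchy--Schwarz inequality give $\int_{A_0}k/(Nd)\le C$. Finally, for $i\ge1$,
\[
 \int_{A_i}\frac{k}{Nd}\le\frac si\Bigl(\frac Ns\Bigr)^{1/4}\int_{A_i}(Nd)^{-5/4}
 \le\frac Ci\Bigl(\frac sN\Bigr)^{3/4}.
\]
The sum of these terms is at most $C(s/N)^{3/4}\log N\le C$, by \eqref{eq:range}.
\end{proof}

\subsection{Hilbert transforms with a periodic factor}
For $g\in C_c^\infty(\R)$, let $\widehat g(\xi)=\int g(u)e^{-i\xi u}\dd u$ and $S_Jg(\theta)=\int_J\widehat g(\xi)e^{i\xi\theta}\dd\xi$. The variational Carleson operator with exponent $3$ is
\[
 \Var g(\theta)=\sup_{k}\ \sup_{\xi_0<\dots<\xi_k}
 \Bigl(\sum_{j=1}^k|S_{[\xi_{j-1},\xi_j]}g(\theta)|^3\Bigr)^{1/3}.
\]
Let $\mathrm M$ be the Hardy--Littlewood maximal operator. We use the inequality
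\begin{equation}\label{eq:sparse}
 \Bigl|\int_\R(\Var g)\,h\Bigr|\le C\int_\R(\mathrm M|g|^2)^{1/2}\,\mathrm Mh
 \qquad(g,h\in C_c^\infty(\R)).
\end{equation}
This is \cite[Theorem~1]{DDU2018} with $r=3$ and $p=2$, in the form displayed directly after that theorem.

\begin{lemma}[Exponential distribution]\label{lem:exponential}
If $g\in C_c^\infty(\R)$ is supported in $[-7,7]$ and $|g|\le1$, then
\[
 |\{\theta\in(0,\pi):\Var g(\theta)>\lambda\}|\le Ce^{-c\lambda}\qquad(\lambda>0).
\]
\end{lemma}
\begin{proof}
Call this set $E$. It is open, since $\Var g$ is a supremum of continuous functions, and we may assume it is nonempty. Let $h\ge0$ increase to $1_E$ in \eqref{eq:sparse}. We have $\mathrm M|g|^2(x)\le C/(1+|x|)$, and $\mathrm M1_E(x)\le C|E|/|x|$ for $|x|\ge7$. The weak type $(1,1)$ inequality for $\mathrm M$ then gives
\[
 \lambda|E|\le C|E|+C\int_0^1\min\{14,C|E|/t\}\dd t\le C|E|\log(10/|E|).\qedhere
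\]
\end{proof}

\begin{lemma}[Periodic factors]\label{lem:periodic}
Let $\phi(u)=\sum_{l\in\mathbb Z}a_le^{ilu}$ with $(a_l)\in\ell^{3/2}$. If $g\in C_c^\infty(\R)$ and $|g|\le1$, then
\[
 \sup_{\sigma>0}\Bigl|\int_{|\theta-u|>1/\sigma}\frac{g(u)\phi(\sigma u)}{\theta-u}\dd u\Bigr|
 \le C\|a\|_{\ell^{3/2}}\bigl(1+\Var g(\theta)\bigr).
\]
\end{lemma}
\begin{proof}
The kernel
\[
 K(v)=2\int_0^{1/2}\!\!\int_0^b\sin(\xi v)\dd\xi\dd b=\frac1v-\frac{2\sin(v/2)}{v^2}
\]
differs from $v^{-1}1_{\{|v|>1\}}$ by $O(1/(1+v^2))$. Replacing the truncated kernel by $\sigma K(\sigma(\theta-u))$ therefore changes the integral by at most $C\|\phi\|_{L^2(0,2\pi)}\le C\|a\|_{\ell^{3/2}}$. The Fourier series of $\phi$ converges locally in $L^2$, so the new integral equals
\[
 -i\sum_la_le^{il\sigma\theta}\int_0^{1/2}
 \bigl(S_{[-l\sigma,(b-l)\sigma]}g(\theta)-S_{[-(b+l)\sigma,-l\sigma]}g(\theta)\bigr)\dd b.
\]
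For fixed $b\le1/2$, these frequency intervals have disjoint interiors. H\"older's inequality bounds the expression by $\|a\|_{\ell^{3/2}}\Var g(\theta)$.
\end{proof}

\subsection{The upper estimate}\label{sec:maximal}
Let $\Lag_{N,s}$ denote Lagrange interpolation on $X_{N,s}$.

\begin{proposition}[A maximal estimate for consecutive degrees]\label{prop:maximal}
If $f\in C(I)$ and $\|f\|\le1$, then for $\lambda>0$,
\[
 \Bigl|\Bigl\{\theta\in(0,\pi):\max_{1\le s\le N/\log^2N}|\Lag_{N,s}f(\cos\theta)|>\lambda\Bigr\}\Bigr|\le Ce^{-c\lambda}.
\]
\end{proposition}
\begin{proof}
Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\int\chi=1$. For $0\le j\le7$, put
\begin{gather*}
 \Gamma_j=\{t\in[-2\pi,2\pi]:\cos(Nt+\pi j/4)=0\},\\
 g_j(u)=\sum_{t\in\Gamma_j}f(\cos t)\sin(Nt+\pi j/4)\,\chi(N(u-t)).
\end{gather*}
The bumps in $g_j$ have disjoint supports, so $g_j$ satisfies the hypotheses of Lemma~\ref{lem:exponential}. The $g_j$ do not depend on $s$. It therefore suffices to prove that
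\begin{equation}\label{eq:pointwise}
 |\Lag_{N,s}f(\cos\theta)|\le C\Bigl(1+\sum_{j=0}^7\Var g_j(\theta)\Bigr)
 \qquad(\theta\in(0,\pi)\setminus\Lambda).
\end{equation}

Let $\phi_j(u)=1/w(u)$ when $\langle4u/\pi\rangle\equiv j\pmod8$, and $\phi_j(u)=0$ otherwise. Each $\phi_j$ is a translate of the $2\pi$-periodic function that equals $|2\cos4u|^{-1/4}$ for $|u|<\pi/8$ and vanishes on the rest of the period. Its Fourier coefficients are $O(|l|^{-3/4})$, as one sees by removing intervals of length $1/|l|$ at the two singularities and integrating by parts. They therefore belong to $\ell^{3/2}$.

We claim that
\begin{equation}\label{eq:representation}
 \Lag_{N,s}f(\cos\theta)=-\frac{\Omega(\theta)}2\sum_{j=0}^7
 \int_{|\theta-u|>1/N}\frac{g_j(u)\phi_j(su)}{\theta-u}\dd u+O(1).
\end{equation}
Pairing $t$ with $-t$ modulo $2\pi$ shows that Lagrange's formula can be written as
\begin{equation}\label{eq:lagrange}
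 \Lag_{N,s}f(\cos\theta)=\Omega(\theta)\sum_{\substack{t\in\Lambda\\-\pi\le\theta-t<\pi}}
 \frac{f(\cos t)}{\Omega'(t)}\,\tfrac12\cot\tfrac{\theta-t}2.
\end{equation}
We compare the terms of \eqref{eq:lagrange} with the contributions of the individual bumps to \eqref{eq:representation}, in the notation of Lemma~\ref{lem:errors}.

Suppose first that $t$ is remote and $2/N\le|\theta-t|<\pi$. Exactly one $j$ has $\phi_j(su)\ne0$ for $|u-t|\le1/N$, and for this $j$ we have $\Phi(t)\equiv Nt+\pi j/4\pmod{2\pi}$. Thus $t\in\Lambda$ if and only if $t\in\Gamma_j$, and bumps at $t$ from the other grids contribute nothing. For $|u-t|\le1/N$,
\[
 \frac{\phi_j(su)}{\theta-u}=\frac1{w(st)(\theta-t)}
 \Bigl(1+O\Bigl(\frac1{Nd(t)}+\frac1{N\Delta(t)}\Bigr)\Bigr),
\]
while $\frac12\cot\frac{\theta-t}2=(\theta-t)^{-1}(1+O(\Delta(t)))$. By \eqref{eq:Omega-derivative} and $|\Omega(\theta)|\le C\rho(\theta)$, the term at a node $t$ and the contribution of its bump differ by $O(k(t)\eta(t)/N)$.

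At every other node or bump centre $t$, we have $\eta(t)\ge c$. By \eqref{eq:Omega-size}, the term of \eqref{eq:lagrange} at such a node is $O(k(t)/N)$. The contribution of such a bump is also $O(k(t)/N)$. Indeed, $|\theta-u|\ge\Delta(t)/3$ on the relevant range, and $\int_{|u-t|\le1/N}w(su)^{-1}\dd u\le C/(N\rho(t))$, where we use \eqref{eq:w-integral} if $t$ is not remote.

The sets $\Lambda$ and $\Gamma_j$ are each $c/N$-separated, and $k\eta$ changes by a bounded factor on intervals of length $1/N$. The total error is therefore at most $C\int_{-7}^7k\eta\le C$. This proves \eqref{eq:representation}.

We now bound each integral in \eqref{eq:representation}, multiplied by $\rho(\theta)$, in three ranges. The range $|\theta-u|>1/s$ contributes at most $C(1+\Var g_j(\theta))$ by Lemma~\ref{lem:periodic}. The range $d(\theta)/4\le|\theta-u|\le1/s$ contributes $O(1)$ by \eqref{eq:middle}. The range $1/N<|\theta-u|<d(\theta)/4$ is empty unless $d(\theta)>4/N$. In that case the segment from $\theta$ to $u$ stays at distance at least $d(\theta)/2$ from $\mathcal T$, and so
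\[
 \rho(\theta)\phi_j(s\theta)\le C,\qquad
 \rho(\theta)|\phi_j(su)-\phi_j(s\theta)|\le C|u-\theta|/d(\theta).
\]
Up to $O(1)$, this range contributes a bounded multiple of the difference of two truncated Hilbert transforms of $g_j$. Lemma~\ref{lem:periodic} with $\phi=1$ bounds these by $C(1+\Var g_j(\theta))$. This proves \eqref{eq:pointwise}.
\end{proof}

\subsection{Construction of the arrays}

\begin{proof}[Proof of Theorem~\ref{thm:lagrange}: necessity]
Take $N_1$ large, and put $N_{i+1}=N_i+\lfloor N_i/\log^2N_i\rfloor$. Define
\begin{equation}\label{eq:array}
 X_n=X_{N_i,\,n-N_i}\qquad(N_i<n\le N_{i+1}),
\end{equation}
and use the Chebyshev nodes for $n\le N_1$. Since $\log^3N_{i+1}-\log^3N_i\ge c$, we have $\log i\le C\log\log N_i$.

Apply Proposition~\ref{prop:maximal} with $N=N_i$ and with $\lambda$ a sufficiently large absolute multiple of $\log i$. The exceptional measures are summable in $i$. The map $\theta\mapsto\cos\theta$ preserves null sets, so the Borel--Cantelli lemma gives, for every $f\in C(I)$,
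\[
 \limsup_{n\to\infty}\frac{|\Lag_nf(x)|}{\log\log n}\le C\|f\|
 \qquad\text{for almost every }x\in I.
\]
Subtracting a polynomial from $f$ does not change the left side. Doing so along a sequence of polynomials converging uniformly to $f$ proves \eqref{eq:slow}. If (i) fails, then $\log\log n=O(b_n)$ with a constant depending on the sequence, and this array violates (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Only large $n$ matter. If $r_n+1\le n/\log n$, then $\ell_n=\log\log n$. For these $n$, take $X_n$ from \eqref{eq:array} and $p_n=\Lag_nf$, and use \eqref{eq:slow}. For the remaining large $n$, we have $1\le r_n\le n$ and $\ell_n=\log(n/(r_n+1))$. Take the Chebyshev nodes and the polynomial from Lemma~\ref{lem:chebyshev}. Then
\[
 \|p_n\|\le\|f\|+C(1+\ell_n)E_{n-1}(f)=o(\ell_n).\qedhere
\]
\end{proof}

\section{Further questions}\label{sec:questions}

The sets in \eqref{eq:array} are not nested. Theorem~\ref{thm:main}(i) applies to nested arrays, but we do not know whether such an array can satisfy \eqref{eq:slow}. A negative answer would mean that Newton series must diverge faster than general Lagrange processes.

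Our lower bound gives no control on the smoothness of the function. One may ask which moduli of continuity permit almost everywhere divergence for every array, and how the answer depends on the margin.

Finally, we have not optimized the powers of $L$ in Proposition~\ref{prop:one-row}. That proposition forces height $M$ on a proportion $e^{-CM}$ of most cells. The constant $2/\pi$ in the uniform-norm results of \cite{Tao2026,Yang2026} suggests asking whether the proportion $e^{-(\pi/2+o(1))M}$ can be attained for arbitrary nodes.

\end{document}
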